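# The computational threshold for counting independent sets in linear hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

Hermon, Sly and Zhang [11] gave an FPRAS for counting independent sets in $k$-uniform linear hypergraphs of maximum degree at most $c\,2^k/k^2$. Qiu and Wang [14] showed that there is no FPRAS once the degree reaches $5\cdot2^{k-1}+1$, unless NP = RP. In this paper we close the gap, including the constant: the threshold is $(\kappa+o(1))2^k$, where $\kappa\approx1.467$ is explicit. Below it, the Glauber dynamics has spectral gap $\Omega(1/n)$ on every linear hypergraph with $n$ vertices. The threshold exceeds the uniqueness threshold of the regular hypertree by a factor of order $k$, and agrees asymptotically with that of a two-state anti-ferromagnetic spin system on graphs. The main ingredient of the proof is a message whose contraction ratio is largest at the fixed point of the tree recursion, in the spirit of Sinclair, Srivastava and Thurley [16]. Since correlation decay is unavailable, we use the message to control the second differences of an arbitrary function of the independent set.

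## 1 Introduction

### 1.1 Background

An *independent set* of a hypergraph $H=(V,E)$ is a subset of $V$ that contains no edge. Counting these sets is the same as counting the solutions of a monotone CNF formula, and it is a basic test case for counting and sampling in the regime of the Lovász local lemma. Throughout, $H$ is $k$-uniform, has $n$ vertices, and has maximum degree at most $\Delta$.

For graphs, the complexity of such problems is governed by a phase transition. An anti-ferromagnetic two-state spin system has an approximation scheme on regular graphs in the interior of the uniqueness region of the regular tree [20, 16, 13]. In the non-uniqueness region it has none, unless NP = RP [17, 18].

For general hypergraphs the threshold has order $2^{k/2}$ [1, 11]. The hard instances, however, are graphs in disguise, whose edges overlap in about $k/2$ vertices. This directs attention to *linear* hypergraphs, in which two edges share at most one vertex.

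In the linear case even the order of the threshold has been unclear. The best algorithm that we know of works for $\Delta\le c\,2^k/k^2$ [11], while hardness is known for $\Delta\ge5\cdot2^{k-1}+1$ [14]. Between the two lies the uniqueness threshold of the regular hypertree, which has order $2^k/k$ [1]. By analogy with graphs, one might expect that to be the answer.

### 1.2 Contributions

We show that the threshold lies well beyond hypertree uniqueness, and we determine it asymptotically. Let $x^\star\approx1.2785$ be the positive solution of $x=1+e^{-x}$, and put

$$J_c=x^\star(1+e^{x^\star})\approx5.8696,\qquad \kappa=J_c/4\approx1.467 .$$

One step of the *Glauber dynamics* picks a uniformly random vertex and resamples its membership in the independent set, given the rest.

**Theorem 1.1** *For every $\varepsilon\in(0,\kappa)$ there is a $k_0$ such that the following holds for $k\ge k_0$. On every $k$-uniform linear hypergraph of maximum degree at most $(\kappa-\varepsilon)2^k$, the Glauber dynamics has spectral gap at least $\varepsilon/(60n)$.*

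**Corollary 1.2** *On these hypergraphs, the Glauber dynamics mixes in $O(n^2/\varepsilon)$ steps, and there is an FPRAS for the number of independent sets.*

The constant cannot be improved. The next statement uses the reduction of Qiu and Wang [14]; we only calculate its threshold more accurately.

**Theorem 1.3** *Let $k\ge3$ and $\Delta>\kappa2^k+1$. Unless NP = RP, there is no FPRAS for counting independent sets in $k$-uniform linear hypergraphs of maximum degree at most $\Delta$.*

We briefly describe the proof of Theorem 1.1. A Bochner-type identity reduces the spectral gap to a lower bound on a quadratic form in the discrete gradient of a function. After some local averaging, each edge contributes

$$\sum_{v\neq w}a_va_w=\Big(\sum_v a_v\Big)^2-\sum_v a_v^2 ,$$

where $a_v$ is the gradient at its vertex $v$. The mode responsible for non-uniqueness on the hypertree has all the $a_v$ of one sign. It is harmless here, and this is where we gain over correlation decay. What remains is a negative part, which must be paid for by the vertices of the edge.

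A message tells us how to divide this cost. We prove that the worst edge has only two vertices that matter, so that the problem becomes one about a two-state spin system. As in [16], concavity then leaves a single parameter, and the worst value of that parameter is the fixed point of the tree recursion.

**Remark:** Our result is asymptotic in $k$, and our algorithm is randomized. We do not know whether there is a deterministic algorithm, or $O(n\log n)$ mixing, up to the same threshold.

### 1.3 Related work

Rapid mixing for hypergraph independent sets was first proved by path coupling [2]. Bezáková *et al* [1] developed correlation decay for the problem and proved hardness for $\Delta\ge5\cdot2^{k/2}$. Hermon, Sly and Zhang [11] matched this up to a constant by information percolation. Besides the bound quoted above for linear hypergraphs, they reached $\Delta\le c\,2^k/k$ on random regular hypergraphs. Perfect samplers [15] and deterministic algorithms [7] are known in comparable or smaller ranges.

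The message method for anti-ferromagnetic systems is due to Sinclair, Srivastava and Thurley [16] and Li, Lu and Yin [13], following work of Restrepo *et al* [19] on the hard-core model. Messages have been used to prove rapid mixing within the uniqueness region by Efthymiou *et al* [6] and by Chen, Liu and Vigoda [5].

The Bochner-type identity that we start from is a case of the one in Boudou *et al* [3]. The observation that only the negative part of a repulsive interaction obstructs mixing underlies recent results on random regular graphs beyond uniqueness [4, 9].

## 2 Preliminaries

### 2.1 Notation

Fix $\varepsilon$, and put $J=J_c-4\varepsilon$, so that $\Delta\le J2^{k-2}$. Let

$$m=k-1,\qquad Q=\binom m2,\qquad R=\lceil\log k\rceil .$$

Asymptotic notation refers to $k\to\infty$ with $\varepsilon$ fixed, uniformly in everything else. The letter $C$ denotes constants that depend at most on $\varepsilon$. We write $\sigma+v$ and $\sigma-v$ for the insertion and deletion of a vertex.

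Let $\Omega$ be the family of independent sets. For $\sigma\in\Omega$ and $v\notin\sigma$, a *blocker* of $v$ is an edge $f\ni v$ with $f-v\subseteq\sigma$. Let $\Omega_v$ consist of the $\sigma\in\Omega$ that omit $v$ and in which $v$ has no blocker. This family is closed under taking subsets.

**Definition 2.1 (Petals).** *Let $\sigma\in\Omega_v$. An edge $f\ni v$ is a* petal *of $v$ in $\sigma$ if exactly two vertices of $f-v$ lie outside $\sigma$, and $\sigma\cup(f-v)\in\Omega$. We write $\mathrm{Pet}_v(\sigma)$ for the set of petals, and $X_v(\sigma)=|\mathrm{Pet}_v(\sigma)|/Q$.*

Each blocker can be turned into a petal in $Q$ ways. Thus $X_v$ serves as an estimate, read off from a single configuration, of the mean number of blockers of $v$.

### 2.2 A two-state spin system

Take a $\Delta$-regular graph and add $k-2$ new vertices to each edge. Summing over the new vertices gives a two-state spin system on the graph, in which an edge with both ends occupied has weight $1-b$, where $b=2^{2-k}$, and all other weights are 1. Writing the occupation probability as $p=1/(1+e^x)$, its recursion on the $d$-ary tree is

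$$x\mapsto-d\log\Big(1-\frac b{1+e^x}\Big).\tag{1}$$

When $b\to0$ and $db\to J_c$, this becomes $F(x)=J_c/(1+e^x)$, with fixed point $x^\star$. We will use the increasing function

$$t(x)=\frac{x}{1+e^{-x}},$$

which satisfies $t(x^\star)=1$.

**Fact 2.2** *For $x>0$ we have $x(J_c-x)\le2+2\cosh x$, with equality at $x^\star$. Consequently, $z\le F(F(z))$ for $z\le x^\star$.*

*Proof.* The derivative of $x+(2+2\cosh x)/x$ is $(x-1-e^{-x})(x+1+e^x)/x^2$. Its minimum is therefore at $x^\star$, where its value is $x^\star+1+e^{x^\star}=J_c$. With $x=F(z)$, we have $(F\circ F)'(z)=x(J_c-x)/(2+2\cosh x)\le1$. The second claim follows since $F(F(x^\star))=x^\star$. ∎

### 2.3 The Bochner identity

Let $L$ be the generator on $\Omega$ that makes each permitted insertion or deletion at rate 1. The transition matrix of the Glauber dynamics is $I+L/(2n)$. All norms are taken with respect to counting measure.

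Fix $g:\Omega\to\mathbb R$, and define $A_v(\sigma)=g(\sigma+v)-g(\sigma)$ on $\Omega_v$. A *term* is a triple $(\sigma,v,w)$ with $v\ne w$, with $v,w\notin\sigma$, and with $\sigma+v+w\in\Omega$. For each term put

$$D_{vw}(\sigma)=A_v(\sigma+w)-A_v(\sigma)=A_w(\sigma+v)-A_w(\sigma).$$

Let $\mathcal E$ be the sum of $D_{vw}(\sigma)^2$ over all terms. For a function $\varphi$ on $[0,\infty)$, write

$$\langle\varphi(X)\rangle=\sum_v\sum_{\sigma\in\Omega_v}\varphi(X_v(\sigma))\,A_v(\sigma)^2 .$$

Then $\mathcal N\triangleq\langle1\rangle=-\sum_\sigma g(\sigma)Lg(\sigma)$. A quantity is *negligible* if it is $o(\mathcal N+\mathcal E)$.

A pair $(f,\tau)$ is *open* if $f\in E$, the set $\tau$ is disjoint from $f$, and $\tau+v\in\Omega$ for every $v\in f$. By linearity, $\tau\cup T\in\Omega$ then holds for every $T\subsetneq f$. Sums over $(f,\tau)$ always range over open pairs, and sums over $v\ne w$ are ordered.

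**Fact 2.3** *We have $\|Lg\|^2=2\mathcal N+\mathcal E+\mathcal C$, where*

$$\mathcal C=\sum_{(f,\tau)}\ \sum_{v\ne w\in f}A_v\big(\tau\cup(f-v-w)\big)\,A_w\big(\tau\cup(f-v-w)\big).$$

*Proof.* Expand the square of

$$Lg(\sigma)=\sum_{v:\,\sigma\in\Omega_v}A_v(\sigma)-\sum_{v\in\sigma}A_v(\sigma-v).$$

The diagonal products give $2\mathcal N$. For each term $(\sigma,v,w)$, the products at the four sets between $\sigma$ and $\sigma+v+w$ add up to $D_{vw}(\sigma)^2$. The remaining products come from sets to which $v$ and $w$ can each be added, but not both. These sets have the form $\tau\cup(f-v-w)$ for a unique open pair. ∎

### 2.4 Local averages and typical sets

Both lemmas in this subsection are proved in Appendix A.

Let $(f,\tau)$ be open and $v\in f$. Let $\mathcal E_{f,\tau,v}$ be the contribution to $\mathcal E$ of the terms $(\tau\cup T,v,w)$ with $w\in f$ and $T\subset f$. By linearity, these families of terms are disjoint. For a two-element set $P\subset f-v$, put

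$$\sigma_P=\tau\cup\big((f-v)\setminus P\big).$$

For fixed $v$ and $f$, the map $(\tau,P)\mapsto\sigma_P$ is a bijection onto the sets $\sigma\in\Omega_v$ in which $f$ is a petal. We use this bijection repeatedly.

**Lemma 2.4** *There are numbers $\bar a_v=\bar a_v(f,\tau)$ such that*

$$\sum_{T\subsetneq f-v}\big(A_v(\tau\cup T)-\bar a_v\big)^2\le\mathcal E_{f,\tau,v},\qquad \sum_P\big(A_v(\sigma_P)-\bar a_v\big)^2\le\frac Ck\,\mathcal E_{f,\tau,v}.\tag{2}$$

An edge is *nearly full* in $\sigma$ if at most $2R+5$ of its vertices lie outside $\sigma$. By a *cycle* we mean a cycle in the vertex–edge incidence graph. A set $\sigma\not\ni v$ is *typical for $v$* if it satisfies three conditions.

- **(T1)** At most $4Q$ edges $f\ni v$ have $|(f-v)\setminus\sigma|\le2$.
- **(T2)** No connected family of at most four nearly full edges covers $v$ and contains a cycle.
- **(T3)** Each vertex of a nearly full edge through $v$ lies in at most $2^{k/2}$ nearly full edges.

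**Lemma 2.5** *We have $\langle X\rangle\le C(\mathcal N+\mathcal E)$. The contribution of atypical sets to $\langle1+X\rangle$ is negligible.*

Together, the two lemmas give

$$\sum_{(f,\tau)}\sum_{v\in f}\bar a_v^2\le C(\mathcal N+\mathcal E).\tag{3}$$

## 3 Messages and contraction on a single edge

In this section we prove the inequality from which the constant $\kappa$ arises. Put $\delta=(J_c-J)/30$.

**Theorem 3.1** *There are functions $\alpha,\beta$ on $(0,\infty)$, depending only on $J$, with the following properties. The function $\alpha$ is non-negative, bounded and uniformly continuous, and vanishes near $0$. The function $\beta$ satisfies $|\beta(x)|\le C(1+1/x)$. Moreover:*

*(i) For all $x>0$, $\ J\alpha(x)+x\beta(x)\le(1-\delta)(1+e^{-x})$.*

*(ii) For all $x_1,\dots,x_k>0$ and all real $a_1,\dots,a_k$,*

$$\sum_{v\ne w}a_va_w\ge-\sum_v\big(\beta(x_v)+\alpha(x_v)Z_v\big)a_v^2,\quad\text{where}\quad Z_v=\min\Big\{10,\ 2+\sum_{w\ne v}(e^{x_w}-1)\Big\}.$$

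Part (ii) divides the cost of an edge among its vertices. We will see that part (i) says that every vertex can afford its total share.

Let $\theta=(1-\delta)^2$, and define

$$\psi(x)=\min\{1,\ t(x)/\theta\}.$$

Our message is the function $\phi$ of the occupation probability $p=1/(1+e^x)$ with $\phi'(p)=1/(p\,\psi(x))$. Under this message, the step $\hat x\mapsto x=J/(1+e^{\hat x})$ has contraction ratio $t(x)\psi(\hat x)/\psi(x)$.

It matters that $\psi$ vanishes at $0$. An edge may contain $k-2$ vertices that are almost never blocked, and their combined effect must be small. The message of [16] does not have this feature, so we cannot use it unchanged.

The first lemma merges all the other vertices of an edge into one.

**Lemma 3.2** *Given $x_1,\dots,x_k>0$, define $\hat x_v$ by $e^{\hat x_v}-1=\sum_{w\ne v}(e^{x_w}-1)$, and let $c_v=\psi(\hat x_v)/\psi(x_v)$. Then $\sum_{v\ne w}a_va_w\ge-\sum_vc_va_v^2$.*

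*Proof.* We must show that $(\sum_va_v)^2+\sum_v(c_v-1)a_v^2\ge0$. Suppose that $x_1$ is the largest coordinate. For $w\ne1$ we have $\hat x_w\ge x_1\ge x_w$, so $c_w\ge1$. We may therefore assume that $c_1<1$.

Write $\hat x=\hat x_1$ and $\Psi=\theta\psi(x_1)<1$. Since $\psi(\hat x)<\psi(x_1)\le1$ and $x_w\le\hat x$, we have

$$c_1=t(\hat x)/\Psi,\qquad c_w\ge\Psi/t(x_w)>1\quad(w\ne1).$$

Consider the function

$$\Gamma(x)=(e^x-1)\Big(\frac\Psi{t(x)}-1\Big)=2\Psi\,\frac{\sinh x}x-(e^x-1).$$

It is decreasing, because all its non-constant Taylor coefficients are negative. Also $\Gamma(\hat x)>0$. Hence

$$s\triangleq\sum_{w\ne1}\frac1{c_w-1}\le\sum_{w\ne1}\frac{e^{x_w}-1}{\Gamma(\hat x)}=\frac{e^{\hat x}-1}{\Gamma(\hat x)}=\frac{c_1}{1-c_1}.$$

Applying Cauchy–Schwarz to $a_1=\sum_va_v-\sum_{w\ne1}a_w$ gives

$$a_1^2\le(1+s)\Big[\Big(\sum_va_v\Big)^2+\sum_{w\ne1}(c_w-1)a_w^2\Big].$$

Since $1+s\le1/(1-c_1)$, the lemma follows. ∎

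Next, define

$$h(q)=q(1-q)\log\frac{1-q}q,\qquad 0<q\le\tfrac12 .$$

If $q=1/(1+e^z)$, then $h(q)=q\,t(z)$. The function $h$ is concave, since

$$h''(q)=-2\log\frac{1-q}q-\frac{1-2q}{q(1-q)}\le0 .$$

Its tangent at $p$ is $q\mapsto\gamma(p)+h'(p)q$, where

$$\gamma(p)=p+p^2\log\frac{1-p}p,\qquad h'(p)=(1-2p)\log\frac{1-p}p-1 .$$

Let $p^\star=x^\star/J_c>1/5$, and let $\bar p(x)$ be the point of $[p^\star,1/2]$ nearest to $x/J_c$. On this interval, $\gamma\ge1/5$ and $h'\ge-1$.

The second lemma says that the worst case is the fixed point.

**Lemma 3.3** *For $x>0$ we have $J_c\gamma(\bar p(x))+x\,h'(\bar p(x))\le1+e^{-x}$, with equality at $x^\star$.*

*Proof.* Suppose first that $x^\star\le x\le J_c/2$. Write $x=F(z)$ with $0\le z\le x^\star$. The left side is $J_ch(x/J_c)=xz(1-x/J_c)$. By Fact 2.2 we have $z\le F(x)$, and so the left side is at most

$$\frac{x(J_c-x)}{1+e^x}\le\frac{2+2\cosh x}{1+e^x}=1+e^{-x}.$$

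Both steps are equalities at $x^\star$.

For $x<x^\star$, the left side is affine in $x$ with slope $h'(p^\star)=x^\star\tanh(x^\star/2)-1=-e^{-x^\star}$. It is therefore the tangent at $x^\star$ to the convex function $1+e^{-x}$.

For $x>J_c/2$, the left side equals $J_c/2-x<0$. ∎

*Proof of Theorem 3.1.* By Lemma 3.2, part (ii) follows if, for all $x,\hat x>0$,

$$\psi(\hat x)/\psi(x)\le\beta(x)+\alpha(x)\min\{10,\ 1+e^{\hat x}\}.\tag{4}$$

We give two choices, on overlapping ranges of $x$.

When $t(x)\le1-\delta$, take $\alpha=0$ and $\beta=1/\psi(x)$. Then (4) is clear, and

$$x\beta=(1+e^{-x})\max\{t(x),\theta\}\le(1-\delta)(1+e^{-x}).$$

When $t(x)\ge\theta$, we have $\psi(x)=1$. Take $\alpha=\gamma(\bar p(x))/\theta$ and $\beta=h'(\bar p(x))/\theta$. With $q=1/(1+e^{\hat x})$, concavity gives

$$\psi(\hat x)\le\frac{h(q)}{\theta q}\le\beta+\frac{\alpha}{q}.$$

Also $\psi(\hat x)\le1\le\beta+10\alpha$. This proves (4). By Lemma 3.3 and $\gamma\ge1/5$,

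$$J\alpha+x\beta\le\frac{1+e^{-x}-6\delta}\theta\le\frac{1-3\delta}{(1-\delta)^2}(1+e^{-x})\le(1-\delta)(1+e^{-x}).$$

Both (i) and (4) are preserved by convex combinations. We may thus pass continuously from the first choice to the second on the interval where $\theta\le t(x)\le1-\delta$. The regularity claims are immediate, as $\alpha$ and $\beta$ are constant for $x\ge J_c/2$. ∎

At $x=0$ we give both $\alpha(x)$ and $x\beta(x)$ the value $0$, so that (i) still holds.

## 4 Rapid mixing up to the threshold

Two lemmas connect Theorem 3.1 with Fact 2.3. Their proofs are somewhat technical, and are given in Appendices B and C. The first replaces the gradients in $\mathcal C$ by their local averages. Define

$$\mathcal P=\sum_{(f,\tau)}\ \sum_{v\ne w\in f}\bar a_v\bar a_w .$$

**Lemma 4.1** *For every fixed $\eta\in(0,1]$,*

$$\mathcal C+\frac{\mathcal E}{1+\eta}\ \ge\ \mathcal P-(1+\eta)\langle1-e^{-X}\rangle-o(\mathcal N+\mathcal E).$$

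The second adds up the shares charged to each vertex. For an open pair $(f,\tau)$ and $v\in f$, put $x_v=X_v(\tau)+1/Q$, and define $Z_v$ from these numbers as in Theorem 3.1.

**Lemma 4.2** *We have*

$$\sum_{(f,\tau)}\sum_{v\in f}\beta(x_v)\,\bar a_v^2=\langle X\beta(X)\rangle+o(\mathcal N+\mathcal E),\tag{5}$$

$$\sum_{(f,\tau)}\sum_{v\in f}\alpha(x_v)Z_v\,\bar a_v^2\le J\langle\alpha(X)\rangle+o(\mathcal N+\mathcal E).\tag{6}$$

*Proof of Theorem 1.1.* Apply Theorem 3.1(ii) to each open pair, followed by Lemma 4.2 and Theorem 3.1(i). This gives

$$\mathcal P\ge-(1-\delta)\langle1+e^{-X}\rangle-o(\mathcal N+\mathcal E).$$

Now use Fact 2.3, and Lemma 4.1 with $\eta=\delta/2$:

$$\|Lg\|^2\ge\big\langle2-(1+\eta)(1-e^{-X})-(1-\delta)(1+e^{-X})\big\rangle+\frac\eta{1+\eta}\,\mathcal E-o(\mathcal N+\mathcal E).$$

The function inside the brackets equals $\delta(1+e^{-X})-\eta(1-e^{-X})$, which is at least $\delta/2$. For large $k$ we conclude that

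$$\|Lg\|^2\ge\frac\delta4\,\mathcal N=\frac\varepsilon{30}\,\mathcal N .$$

If $-Lg=\lambda g$ with $\lambda>0$, then $\|Lg\|^2=\lambda\mathcal N$ and $\mathcal N>0$, so $\lambda\ge\varepsilon/30$. The dynamics is irreducible, and hence $I+L/(2n)$ has spectral gap at least $\varepsilon/(60n)$. ∎

*Proof of Corollary 1.2.* The transition matrix is an average of orthogonal projections, and $|\Omega|\le2^n$. The gap therefore gives total variation distance $\xi$ after $O\big(\varepsilon^{-1}n(n+\log(1/\xi))\big)$ steps.

To count, insert the edges one at a time. Every intermediate hypergraph satisfies the hypotheses of Theorem 1.1. Each insertion multiplies the count by the probability that a uniform independent set does not contain the new edge, and this probability is at least $1/2$. Estimating these factors by sampling gives an FPRAS in the standard way [12]. ∎

For the hardness result we use the following theorem.

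**Theorem 4.3 (Sly and Sun [18]; see also [8])** *Let $\Delta\ge3$. Consider an anti-ferromagnetic two-state spin system with positive weights, whose recursion on the $(\Delta-1)$-ary tree has derivative less than $-1$ at its fixed point, so that the Gibbs measure is not unique. Unless NP = RP, its partition function has no FPRAS on $\Delta$-regular graphs.*

*Proof of Theorem 1.3.* The construction in Section 2.2 turns a $\Delta$-regular graph with $M$ edges into a $k$-uniform linear hypergraph of maximum degree $\Delta$. Its number of independent sets is $2^{(k-2)M}$ times the partition function of the spin system described there.

Let $d=\Delta-1$, so that $db>J_c$. Let $x$ be the fixed point of (1), and let $p=1/(1+e^x)$. Then

$$dbp\le x\le\frac{dbp}{1-bp}.$$

The first inequality gives $x(1+e^x)>J_c$, so $x>x^\star$. By the second, the derivative of (1) at $x$ is

$$-\frac{db\,p(1-p)}{1-bp}\le-x(1-p)=-t(x)<-1 .$$

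Theorem 4.3 now applies. ∎

# Appendix

## A Proofs of Lemmas 2.4 and 2.5

We begin with an estimate on the discrete cube.

**Lemma A.1** *Let $G$ be a function on the subsets of a set $Y$ of size $s$, with mean $\bar G$. Let $\mathcal E_\ell$ be the sum of $(G(T)-G(T-y))^2$ over all $y\in T\subseteq Y$ with $|Y\setminus T|=\ell$. Then*

$$|G(Y)-\bar G|\le\Big(\frac{\mathcal E_0}s\Big)^{1/2}+\frac Cs\Big(\sum_{\ell\ge1}\frac{\mathcal E_\ell}{(\ell+1)^2}\Big)^{1/2}.$$

*Proof.* Let $M_\ell$ be the mean of $G$ over the sets that miss $\ell$ elements, and let $\pi_\ell=\Pr[\mathrm{Bin}(s,1/2)>\ell]$. Then

$$G(Y)-\bar G=\sum_{\ell<s}\pi_\ell(M_\ell-M_{\ell+1}),\qquad (M_\ell-M_{\ell+1})^2\le\frac{\mathcal E_\ell}{s\binom{s-1}\ell}.$$

Separate the summand $\ell=0$, and apply Cauchy–Schwarz to the rest. It remains to note that

$$\sum_{\ell\ge1}\frac{(\ell+1)^2\pi_\ell^2}{s\binom{s-1}\ell}=O(s^{-2}).$$

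Indeed, the summands with $\ell\le4$ are $O(s^{-2})$, those with $5\le\ell\le s-6$ are $O(s^{-4})$, and the others are exponentially small. ∎

*Proof of Lemma 2.4.* The function $G(T)=A_v(\tau\cup T)$ is defined for $T\subsetneq f-v$. Extend it to $T=f-v$ by the mean of its $m$ neighbouring values, and let $\bar a_v$ be the mean of the extension over the cube.

Any two of these neighbours are joined by a path of length two that avoids $f-v$. Hence the extension adds at most $(2/m)\mathcal E_{f,\tau,v}$ to the sum of squared increments. The Laplacian of the cube has spectral gap 2, and this gives the first inequality in (2).

For the second, let $\bar G_P$ be the mean of $G$ over the subsets of $(f-v)\setminus P$. Apply Lemma A.1 to each of these subcubes. An increment at level $\ell$ occurs in $\binom{\ell+2}2\le(\ell+1)^2$ of them, so

$$\sum_P\big(A_v(\sigma_P)-\bar G_P\big)^2\le\frac Ck\,\mathcal E_{f,\tau,v}.$$

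Finally, $(\bar G_P-\bar a_v)^2\le2^{2-m}\mathcal E_{f,\tau,v}$ by the first inequality. ∎

Fix $v$. Let $\mathcal E_v$ be the contribution to $\mathcal E$ of the terms $(\sigma,v,w)$. Let $\mathbf E_0$ and $\Pr_0$ refer to a uniformly random subset of $V-v$.

**Lemma A.2** *For every increasing function $W$ on the subsets of $V-v$,*

$$\sum_{\sigma\in\Omega_v}W(\sigma)A_v(\sigma)^2\le\mathcal E_v+\|A_v\|^2\log\mathbf E_0e^W .$$

*Proof.* Let $L_0$ be the generator that flips each element of $V-v$ at rate 1. Let $\Phi>0$ be the top eigenfunction of $L_0+W$, with eigenvalue $\lambda$. The logarithmic Sobolev inequality on the cube [10] states that $\mathrm{Ent}(G^2)\le-\mathbf E_0[G\,L_0G]$. With the variational formula for entropy, it gives $\lambda\le\log\mathbf E_0e^W$.

Both $e^{sL_0}$ and multiplication by $e^{sW}$ preserve non-negative increasing functions. By the Trotter formula and the Perron–Frobenius theorem, $\Phi$ is increasing.

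Let $L_v$ be the generator obtained by suppressing the moves that leave $\Omega_v$. These are all insertions, so $L_v\Phi\le L_0\Phi$ on $\Omega_v$. Thus $W\le\lambda-L_v\Phi/\Phi$ there. Finally, summing over adjacent pairs in $\Omega_v$,

$$-\sum_\sigma A_v^2\,\frac{L_v\Phi}\Phi=\sum_{\sigma\sim\sigma'}\big(\Phi(\sigma)-\Phi(\sigma')\big)\Big(\frac{A_v(\sigma)^2}{\Phi(\sigma)}-\frac{A_v(\sigma')^2}{\Phi(\sigma')}\Big)\le\mathcal E_v .\qquad∎$$

*Proof of Lemma 2.5.* Let $Q\bar X$ be the number of edges counted in (T1). Then $\bar X$ is increasing and $\bar X\ge X_v$. By linearity, $Q\bar X$ is a sum of independent indicators under $\Pr_0$, and $\mathbf E_0\bar X\le(1+o(1))J/2\le3$. Hence $\mathbf E_0e^{s\bar X}\le e^{4s}$ for $0\le s\le k$. Lemma A.2 with $W=\bar X$ gives the first claim.

Being atypical is an increasing event, and we now bound its probability. Condition (T1) fails with probability $e^{-\Omega(Q)}$.

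Any given $j\le4$ edges are all nearly full with probability at most $2^{-jk+o(k)}$. This is because each has at least $k-4$ vertices other than $v$ that lie in none of the others, and because $R=O(\log k)$.

If (T2) fails, order the family so that the first edge contains $v$ and each edge meets the earlier ones. Some edge, say the $j$th, meets the union of the earlier ones in two vertices, and by linearity these two vertices determine it. There are thus at most $(3k\Delta)^{j-1}(3k)^2$ choices for the first $j$ edges. So (T2) fails with probability at most $2^{-k+o(k)}$.

The expected number of pairs of intersecting nearly full edges, the first containing $v$, is at most $2^{o(k)}$. By Markov's inequality, (T3) fails with probability at most $2^{-k/2+o(k)}$.

Now take $W=\sqrt k\,(1+\bar X)\mathbf 1_{\text{atypical}}$. By Cauchy–Schwarz, $\mathbf E_0e^W\le1+2^{-k/6}e^{5\sqrt k}\le2$. Lemma A.2 then bounds the contribution of atypical sets by $(\mathcal N+\mathcal E)/\sqrt k$. ∎

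## B Proof of Lemma 4.1

Let $\rho\in\Omega$, and let $f$ be a blocker of $v$ in $\rho$. For $w\in f-v$, define

$$d_w(\rho,f)=A_w(\rho-w)-2^{2-k}\sum_{T\subseteq f-v-w}A_w\big((\rho\setminus f)\cup T\big),\qquad u(\rho,f)=\sum_{w\in f-v}d_w(\rho,f).$$

We will see that $\mathcal C-\mathcal P$ is essentially linear in $u$. We then bound $u$ by two disjoint parts of $\mathcal E$.

Call a term $(\sigma,w,w')$ *near* if some edge containing $w$ and $w'$ has exactly three vertices outside $\sigma$, and *far* otherwise. This splits $\mathcal E$ as $\mathcal E^{\rm near}+\mathcal E^{\rm far}$.

### B.1 Increments within a blocker

Apply Lemma A.1 to each $d_w(\rho,f)$, with $s=k-2$. Suppose that a term $(\sigma,w,w')$ appears at level $\ell$. The term determines $f$ and $\rho\setminus f$, and leaves $\ell+1$ choices for $v$. The terms at level $0$ are near. Therefore

$$\mathcal S_1\triangleq\sum_{(\rho,f)}u(\rho,f)^2\le m\sum_{(\rho,f)}\sum_wd_w(\rho,f)^2\le\mathcal E^{\rm near}+o(\mathcal E).\tag{7}$$

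For an open pair $(f,\tau)$, put $\rho_v=\tau\cup(f-v)$, and write

$$A_w\big(\tau\cup(f-v-w)\big)=\bar a_w+\tilde d_{wv}.$$

By (2), $\tilde d_{wv}$ differs from $d_w(\rho_v,f)$ by at most $(2^{2-k}\mathcal E_{f,\tau,w})^{1/2}$. Expanding the products gives

$$\mathcal C=\mathcal P+\sum_{(f,\tau)}\Big[2\sum_v\bar a_v\sum_{w\ne v}\tilde d_{wv}+\sum_{v\ne w}\tilde d_{vw}\tilde d_{wv}\Big].$$

By (7), the products $\tilde d_{vw}\tilde d_{wv}$ contribute $O(\mathcal E/k)$. By (3) and Cauchy–Schwarz, we may replace $\sum_{w\ne v}\tilde d_{wv}$ by $u(\rho_v,f)$ at negligible cost. By (2) and (7), we may then replace $\bar a_v$ by $Q^{-1}\sum_PA_v(\sigma_P)$.

The sum is now indexed by petals. By Cauchy–Schwarz, (7) and Lemma 2.5, the atypical sets contribute negligibly to it. We obtain

$$\mathcal C=\mathcal P+\sum_v\ \sum_{\sigma\in\Omega_v\text{ typical}}\ \frac2Q\sum_{f\in\mathrm{Pet}_v(\sigma)}A_v(\sigma)\,u\big(\sigma\cup(f-v),f\big)+o(\mathcal N+\mathcal E).\tag{8}$$

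### B.2 Increments across two blockers

Let $\sigma\in\Omega_v$ be typical, and let $S\subseteq\mathrm{Pet}_v(\sigma)$ with $|S|\le R$. Define

$$\sigma^S=\sigma\cup\bigcup_{f\in S}(f-v).$$

This set is independent. Indeed, an edge inside it would be nearly full in $\sigma$ and would meet two members of $S$, contrary to (T2). By linearity, the blockers of $v$ in $\sigma^S$ are exactly the members of $S$. Hence $\sigma^S$ determines $S$, and determines $\sigma$ up to the choice of a pair of vertices in each blocker.

Let $\mathcal R_v$ be the family of all the sets $\sigma^S$. We claim that

$$\mathcal S_2\triangleq\sum_v\sum_{\rho\in\mathcal R_v}\sum_{f\ne f'}\frac1Q\sum_{P\subset f'-v}\big(u(\rho,f)-u(\rho\setminus P,f)\big)^2\le\mathcal E^{\rm far}+o(\mathcal E),\tag{9}$$

where $f$ and $f'$ range over the blockers of $v$ in $\rho$, and $|P|=2$.

Remove the two vertices $w',w''$ of $P$ one after the other, and average over their order. Writing $\rho_T=(\rho\setminus f)\cup T$, the difference in (9) is

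$$\sum_{w\in f-v}\Big[D_{ww'}(\rho-w-w')+D_{ww''}(\rho-w-w'-w'')-\operatorname*{avg}_TD_{ww'}(\rho_T-w')-\operatorname*{avg}_TD_{ww''}(\rho_T-w'-w'')\Big],$$

where $T$ ranges over the subsets of $f-v-w$. We apply the triangle inequality in $\ell^2$ to the four parts, and Cauchy–Schwarz to the sum over $w$.

In each part, a term $(\sigma',w,y)$ occurs together with a path $w,f,v,f',y$, whose two edges have at most three vertices outside $\sigma'$. The term and $v$ determine all the other indices.

Fix one occurrence of the term, and a typical set $\sigma$ that gives rise to its $\rho$. Since $\sigma'\subseteq\rho$ and $|\rho\setminus\sigma|\le2R$, every edge with at most three vertices outside $\sigma'$ is nearly full in $\sigma$. By (T2), there is no second such path from $w$ to $y$, and no such edge contains both $w$ and $y$. We can now bound the four parts.

- In the first part, each term has coefficient $1$, occurs at most once, and is far. This part is at most $\mathcal E^{\rm far}$.
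- In the second, each term has coefficient $1/(m-1)$ and occurs at most once. This part is $O(\mathcal E/k)$.
- In the third and fourth, each term has coefficient at most $2^{2-k}$. The vertex $v$ lies outside $\sigma'$, in an edge through $y$ that has at most three vertices outside $\sigma'$. By (T3), there are at most $2\cdot2^{k/2}$ choices for it. These parts are $O(2^{-k/2}\mathcal E)$.

This proves (9).

### B.3 A birth and death estimate

Fix a typical $\sigma\in\Omega_v$ and a petal $f$. Put $X=X_v(\sigma)\le4$ and $z=1/Q$, and let $r=QX-1$ be the number of other petals. For a set $S$ of other petals with $|S|<R$, let $U(S)=u(\sigma^{S+f},f)$. Define

$$B(\sigma,f)=\sum_{|S|<R}z^{|S|}\Big[U(S)^2+\sum_{f'\in S}\big(U(S)-U(S-f')\big)^2\Big].$$

A set $\rho\in\mathcal R_v$ with $j$ blockers arises from at most $Q^j$ sets $\sigma$. It arises from at most $Q^{j-1}$ of them once the pair in one blocker is specified. Hence, by (7) and (9),

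$$\sum_v\sum_{\sigma\text{ typical}}\frac1Q\sum_fB(\sigma,f)\le\mathcal S_1+\mathcal S_2\le(1+o(1))\,\mathcal E .\tag{10}$$

We claim that, with $B=B(\sigma,f)$,

$$U(\emptyset)^2\le(1+o(1))\,\frac{1-e^{-X}}X\,B .\tag{11}$$

Choose $j<R$ with $\sum_{|S|=j}z^jU(S)^2\le B/R$. Let $\tilde U$ equal $U$ on sets of size at most $j$, and vanish on all larger sets. Let $\tilde B$ be the expression defining $B$, formed from $\tilde U$ and summed over all $S$. Since $rz\le4$, we have $\tilde B\le(1+4/R)B$.

Expand $\tilde U=\sum_Ic_I\chi_I$ in the orthonormal product basis for the probability measure $z^{|S|}/(1+z)^r$. In this basis,

$$\chi_I(\emptyset)^2=z^{|I|},\qquad \tilde B=(1+z)^r\sum_I\big(1+(1+z)|I|\big)c_I^2 .$$

By Cauchy–Schwarz,

$$U(\emptyset)^2\le\frac{\tilde B}{(1+z)^r}\sum_I\frac{z^{|I|}}{1+|I|}=\tilde B\,(1+z)\,\frac{1-(1+z)^{-(r+1)}}{(r+1)z}.$$

Since $(r+1)z=X$ and $(1+z)^{r+1}\le e^X$, this proves (11).

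It follows from (11) that

$$2A_v(\sigma)U(\emptyset)\ge-\frac{B(\sigma,f)}{1+\eta}-(1+\eta)(1+o(1))\,\frac{1-e^{-X}}X\,A_v(\sigma)^2 .$$

Insert this into (8), recall that there are $QX$ petals, and use (10). This proves Lemma 4.1. ∎

## C Proof of Lemma 4.2

The factor $Z_v$ accounts for configurations in which another vertex of $f$ is blocked. We construct these configurations first.

Fix $v\in f$. Call an open pair $(f,\tau)$ *good* if some $\sigma_P$ is typical for $v$. For a good pair and each $w\in f-v$, choose a family $\mathcal W_w\subseteq\mathrm{Pet}_w(\tau)$ of size $\min\{|\mathrm{Pet}_w(\tau)|,3Q\}$. The *targets* of $(f,\tau)$ are the following weighted sets.

- The sets $\tau\cup T$ with $T\subsetneq f-v$. Each has weight $1$.
- The sets $\tau\cup T\cup\bigcup_{e\in S}(e-w)$, where $w\in f-v$, $\ T\subseteq f-v-w$, $\ S\subseteq\mathcal W_w$ and $1\le|S|\le R$. Each has weight $Q^{-|S|}$.

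For a target of the first kind we take $S=\emptyset$. The vertices of a target that lie outside $\tau\cup T$ are called *added*.

**Lemma C.1** *Let $\sigma'$ be a target of a good pair. Then:*

*(a) $\sigma'\in\Omega_v$.*

*(b) If $S=\emptyset$, no vertex of $f-v$ has a blocker in $\sigma'$. Otherwise $w$ is the only one that does, and its blockers are the members of $S$.*

*(c) $\mathrm{Pet}_v(\sigma')\setminus\{f\}=\mathrm{Pet}_v(\tau)$. In particular, $|X_v(\sigma')-x_v|\le1/Q$.*

*Proof.* Let $\sigma_P$ be typical. We have $|\sigma'\setminus\sigma_P|\le2R+2$. So $f$, the members of $S$, and every edge with at most three vertices outside $\sigma'$ are nearly full in $\sigma_P$. We apply (T2) to these edges.

(a) If $S=\emptyset$, this holds because the pair is open. Otherwise, the sets $\tau\cup(f-w)$ and $\tau\cup(e-w)$, for $e\in S$, are all independent. An edge inside $\sigma'+v$ would therefore meet two of the edges in $S+f$ away from $w$. This closes a cycle.

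(b) The statement about $w$ follows from linearity. A blocker of another vertex of $f-v$ must contain an added vertex, since the pair is open. It would then close a cycle with $f$ and a member of $S$.

(c) Let $f'\ne f$ be a petal of $v$ in $\tau$ or in $\sigma'$. It contains no added vertex, since that would close a cycle. So it misses the same vertices in both sets. If it is a petal in $\sigma'$, it is clearly one in $\tau$.

Conversely, suppose that $f'$ is a petal in $\tau$, and that some edge lies inside $\sigma'\cup(f'-v)$. That edge meets $f'-v$, and it contains a vertex of $T$ or an added vertex. It therefore closes a cycle with $f'$, $f$ and at most one member of $S$. ∎

*Proof of (5).* We have $x_v\ge1/Q$, so $|\beta(x_v)|\le CQ$. By (2),

$$\sum_{(f,\tau)}\sum_{v\in f}|\beta(x_v)|\,\frac1Q\sum_P\big(A_v(\sigma_P)-\bar a_v\big)^2=O(\mathcal E/k).\tag{12}$$

Let $f$ be a petal of $v$ in $\sigma$, and let $\tau=\sigma\setminus f$. Every other petal in $\sigma$ is a petal in $\tau$, so $x_v\ge X_v(\sigma)$. Consequently,

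$$\frac1Q\sum_{f\in\mathrm{Pet}_v(\sigma)}|\beta(x_v)|\le C\big(1+X_v(\sigma)\big).\tag{13}$$

By (12), (13), Lemma 2.5 and Cauchy–Schwarz, we may replace $\bar a_v^2$ in (5) by $Q^{-1}\sum_PA_v(\sigma_P)^2$. The left side becomes

$$\sum_v\sum_{\sigma\in\Omega_v}A_v(\sigma)^2\,\frac1Q\sum_{f\in\mathrm{Pet}_v(\sigma)}\beta(x_v).$$

If $\sigma$ is typical, it is a target of the good pair $(f,\sigma\setminus f)$. Lemma C.1(c) then gives $x_v=X_v(\sigma)$ for each petal $f$. Atypical sets contribute negligibly to both sides of (5), by (13) and Lemma 2.5. ∎

*Proof of (6).* The factor $\alpha(x_v)Z_v$ is bounded. By (2) and Lemma 2.5, the pairs that are not good contribute negligibly.

Consider a good pair, and let $n_w=|\mathcal W_w|\le3Q$. Since $R\to\infty$, the total weight of its targets is

$$2^m-1+2^{m-1}\sum_{w}\sum_{j=1}^R\binom{n_w}jQ^{-j}\ \ge\ (1-o(1))\,2^{m-1}\Big(2+\sum_w(e^{n_w/Q}-1)\Big).$$

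The right side is at least $(1-\zeta)2^{m-1}Z_v$ for some $\zeta=o(1)$ depending only on $k$. Indeed, if some $n_w=3Q$, we use $e^3>10$. Otherwise $n_w/Q=x_w-1/Q$ for every $w$, and the shifts cost $O(m/Q)$ in total.

Scale down the weights of each good pair so that their total is exactly $(1-\zeta)2^{m-1}Z_v$, and call the new weights $\omega$. The contribution of the good pairs to (6) is then

$$\frac{2^{1-m}}{1-\zeta}\sum_v\sum_{f\ni v}\sum_\tau\sum_{\sigma'}\omega\,\alpha(x_v)\,\bar a_v^2 .\tag{14}$$

Suppose that we replace $\bar a_v$ in (14) by $A_v(\sigma')$. By Lemma C.1(b), for fixed $v$ and $f$ the set $\sigma'$ determines $w$, $S$ and $T$, and it leaves at most $Q^{|S|}$ choices for $\tau$. So each $\sigma'\in\Omega_v$ receives total weight at most $1$ from each $f$.

By Lemma C.1(c) and uniform continuity, $\alpha(x_v)\le\alpha(X_v(\sigma'))+o(1)$. Since $2^{1-m}\Delta\le J$, the modified sum is at most $J\langle\alpha(X)\rangle+o(\mathcal N)$.

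By the triangle inequality in $\ell^2$, it remains to show that

$$2^{1-m}\sum_v\sum_{f\ni v}\sum_\tau\sum_{\sigma'}\omega\,\big(A_v(\sigma')-\bar a_v\big)^2=o(\mathcal E).\tag{15}$$

We pass from $\bar a_v$ to $A_v(\sigma')$ through $A_v(\tau\cup T)$. For given $\tau$ and $T$, the targets have total weight at most $1+me^3$. By (2), the differences $A_v(\tau\cup T)-\bar a_v$ contribute $O(m2^{-m}\mathcal E)$ to (15).

Next, go from $\tau\cup T$ to $\sigma'$ by inserting the added vertices one at a time. Fill the members of $S$ in a fixed order, and the two missing vertices of each in a fixed order. Every intermediate set lies in $\Omega_v$, and there are at most $2R$ steps. Hence $(A_v(\sigma')-A_v(\tau\cup T))^2$ is at most $2R$ times the sum of $D_{vy}(\sigma'')^2$ over the steps $\sigma''\to\sigma''+y$.

Fix $v$, $f$ and such a step. Suppose that it occurs while filling $e$, the $j$th member of $S$. There are at most $2m$ possibilities for $w$, $e$ and the missing pair of $e$:

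- If $y$ is the second vertex of the pair, then $\sigma''+y$ is a target, and so determines $w$. The edge $e$ is the one through $w$ and $y$. There are at most $m$ choices for the first vertex.
- If $y$ is the first vertex, then there are at most $m$ choices for $w$. Each determines $e$, and the second vertex is the remaining vertex of $e-w$ outside $\sigma''+y$.

Each possibility determines the target reached when $e$ has been filled. It thus determines $T$ and the first $j$ members of $S$, and leaves at most $Q^{j-1}$ choices for $\tau$. For each $\tau$, the targets that continue from this one have total weight at most $Q^{-j}(1+1/Q)^{3Q}\le e^3Q^{-j}$.

The step therefore carries total weight at most $2me^3/Q=O(1/k)$. Summing over the at most $\Delta$ edges $f$ through $v$, these differences contribute

$$O\big(2^{1-m}\Delta R\,\mathcal E/k\big)=O\big(\mathcal E\log k/k\big)$$

to (15). This proves (15), and with it (6). ∎
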